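\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}\ }

\title[Welding by counting good scales]{Gaussian multiplicative chaos on two disks:\\ welding by counting good scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

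\begin{document}

\begin{abstract}
We give a short proof of the theorem of Binder and Kojar that two disks, with boundary
lengths given by independent Gaussian multiplicative chaos measures, can be welded along a
H\"older Jordan curve, which is unique up to M\"obius maps and continuous in the parameters.
The proof covers $\gamma_\pm\le 1/3$, in place of $\gamma_\pm<0.1818$, and any coupling of
the two fields. For each measure separately, more than half of the scales around every point
carry a cutoff function of bounded Dirichlet energy, and this is enough to weld. One further
step gives the welding for every subcritical pair of parameters and almost every relative
rotation of the disks.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}\label{part:intro}

\section{Introduction}

A random loop can be built without growing it in time: take two disks, put a random length
measure on each boundary, and glue the boundaries so that the lengths agree. If the resulting
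sphere has a unique conformal structure extending those of the disks, then the seam is a
random Jordan curve, defined up to M\"obius maps. This is the conformal welding problem.

Astala, Jones, Kupiainen and Saksman \cite{AJKS} solved it when one length is a subcritical
Gaussian multiplicative chaos (GMC) and the other is arc length. Sheffield \cite{She} showed
that welding two independent quantum surfaces with the same parameter produces SLE. A direct
construction for two independent GMC lengths, whose parameters may differ, was given by
Kupiainen, McAuley and Saksman \cite{KMS} for sufficiently small parameters, and by Binder and
Kojar \cite{BK} for parameters below $0.1818$. Both papers extend the boundary maps into the
disks and solve a degenerate Beltrami equation. They then have to pair random half-annuli on
the two sides of the seam, which is done by a matching algorithm in \cite{KMS} and by a study
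of the inverse of the chaos in \cite{BK}.

The proof below needs neither the Beltrami equation nor the pairing. We use the same test
function on both disks, namely a cutoff in the common length parameter. Whether it has small
Dirichlet energy in one disk depends on the measure of that disk alone. If this holds at more
than half of the scales for each disk, then it holds for both at a positive fraction of the
scales. So the only probabilistic estimate concerns a single chaos measure, and independence
plays no role.

Several ideas come from earlier work. From \cite{AJKS} we take the plan of finding many
well-behaved scales around every point by a union bound, the use of \cite{JS} for uniqueness,
and the use of analyticity in $\gamma$. The closest relative of our welding criterion is the
work of Lin and Rohde on dendrites \cite{LR} (see also \cite[Section 3]{Hua}), where H\"older
regularity comes from bounds on the logarithmic energy of glued sets at a positive fraction of
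the scales. Adding Dirichlet energies across a seam is central in \cite{VW}. Our decoupling
tool is the Gaussian Brascamp--Lieb inequality, in the form given in \cite{CDP}.

\subsection*{The measures and the homeomorphisms}
Let $\T=\R/\mathbb Z$, and let $X$ be the centred Gaussian field on $\T$ with covariance
$-\log|e^{2\pi ix}-e^{2\pi ix'}|$. For $0\le\gamma<\sqrt2$ and mollifications $X_\eps$ of $X$, put
\[
\tau_\gamma(dx)=\lim_{\eps\to0}e^{\gamma X_\eps(x)-\frac{\gamma^2}{2}\E X_\eps(x)^2}\,dx,
\qquad
h_\gamma(x)=\frac{\tau_\gamma[0,x]}{\tau_\gamma(\T)} .
\]
The white noise field of \cite{AJKS,BK} differs from $X$ by a random constant, which does not
affect $h_\gamma$. For $\gamma\in[0,1/3]$ we use the version that is continuous in $\gamma$
(Lemma~\ref{lem:moments}).

A \emph{welding} of two orientation-preserving homeomorphisms $h_+,h_-$ of $\T$ consists of a
continuous injective loop $\eta$ and conformal maps $f_+,f_-$, from $\D$ and from
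$\hat\C\setminus\overline\D$ onto the two sides of $\Gamma=\eta(\T)$, with boundary values
\[
f_\pm(e^{2\pi ix})=\eta(h_\pm(x)).
\]
Equivalently, $f_+^{-1}\circ f_-$ is the circle homeomorphism $h_+^{-1}\circ h_-$. In the
notation $\phi_\pm=h_\pm^{-1}$ of \cite{BK}, this is $\phi_+\circ\phi_-^{-1}$. The welding is
\emph{normalized} if $f_-(z)=z+O(1/z)$ at infinity. It is \emph{H\"older} if $\eta$ is
H\"older continuous and $f_\pm$ are H\"older continuous up to the boundary.

\section{Main results, SLE loop and Overview}

Let $X_+,X_-$ be two copies of $X$ with an arbitrary joint law, and let $h_\pm$ be the
homeomorphisms built from $X_\pm$ with parameters $\gamma_\pm$.

\begin{theorem}\label{thm:main}
Almost surely, the following statements hold simultaneously for all
$\gamma_+,\gamma_-\in[0,1/3]$ and all $\theta\in\T$.
\begin{enumerate}
\item The maps $h_\pm$ and $h_\pm^{-1}$ are H\"older continuous homeomorphisms of $\T$.
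\item The pair $(h_++\theta,h_-)$ has a H\"older welding, and every other welding of this pair
is its image under a M\"obius map.
\item The normalized loop $\eta$ depends continuously on $(\gamma_+,\gamma_-,\theta)$ in the
uniform norm.
\end{enumerate}
\end{theorem}

With $\theta=0$, this contains both main theorems of \cite{BK}. Independent fields give the
theorem on two copies, and $\gamma_-=0$ gives the theorem on the inverse $h_+^{-1}$.

The same estimates also reach the whole subcritical range, a question raised in \cite{BK} and
\cite{KMS}. The next result is not used in the proof of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:sub}
Fix $\gamma_+,\gamma_-\in[0,\sqrt2)$. Almost surely, $(h_++\theta,h_-)$ has a H\"older
welding, unique up to M\"obius maps, for Lebesgue almost every $\theta$. If
$\gamma_+^2+\gamma_-^2<2$, then almost surely this holds for every $\theta$.
\end{theorem}

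\subsection{SLE loop}
For independent fields, equal parameters $\gamma$ and an independent uniform $\theta$, the law
of the welding homeomorphism is equivalent to that of the SLE$_\kappa$ loop with
$\kappa=2\gamma^2$. This was deduced by Fan and Sung \cite{FS} from the welding theory of
quantum surfaces \cite{She,AHS}, so that case of Theorem~\ref{thm:sub} is known. The case
$\gamma_-=0$ is due to \cite{AJKS}. We make no use of SLE.

\subsection{Overview}
\begin{itemize}
\item In Part~\ref{part:weld} we prove a deterministic welding criterion. We then deduce
Theorem~\ref{thm:main} from a bound on the number of bad scales of one chaos measure.
\item In Part~\ref{part:dev} we prove that bound.
\item In Part~\ref{part:last} we prove Theorem~\ref{thm:sub} and list some open problems. The
appendices contain the basic moment bounds and the Gaussian inequality.
\end{itemize}
Apart from classical function theory, the inputs are the removability theorem of \cite{JS} and
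the textbook properties of GMC stated in Appendix~\ref{app:mom}. No lemma of \cite{BK} or
\cite{KMS} is used.

\section{Notations}

We write $B(t,r)\subset\T$ for the open arc of radius $r$ around $t$. Homeomorphisms of $\T$
preserve orientation. For a measure $\mu$ on $\T$ or $\R$ and $0<a\le1$, let
\[
\|\mu\|_a=\sup_J\frac{\mu(J)}{|J|^a},
\]
where $J$ runs over arcs or intervals. For a homeomorphism $h$, let $\|h\|_a=\|dh\|_a$. Sets
of scales $r>0$ are measured by the \emph{logarithmic measure} $dr/r$.

\subsection{Cutoffs and good scales}
Fix a smooth nonincreasing function $g$ on $[0,\infty)$ with $g=1$ on $[0,\frac12]$, $g=0$ on
$[1,\infty)$ and $|g'|\le3$. For $t\in\T$ and $0<r<\frac12$, let $g_{t,r}(s)=g(\dist(s,t)/r)$.
The energy of a function $G$ on $\T$ is
\[
\mathcal E(G)=\int_{-1/2}^{1/2}\int_\T|G(x+y)-G(x)|^2\,dx\,\frac{dy}{y^2}.
\]

\begin{definition}
A scale $r$ is \emph{$K$-good for $h$ at $t$} if $\mathcal E(g_{t,r}\circ h)\le K$, and
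\emph{$K$-bad} otherwise. For real $N>0$, let $b^K_N(h,t)$ be the logarithmic measure of the
$K$-bad scales in $[e^{-N},\frac12)$.
\end{definition}

Let $G=g_{t,r}\circ h$ and $\mu=dh$. Let $I$ be an arc, or all of $\T$, that contains
$h^{-1}(B(t,r))$, and put $\omega(\rho)=\sup_{|J|=\rho}\mu(J\cap I)$. Then
\begin{equation}\label{eq:incr}
\int_\T|G(x+y)-G(x)|^2\,dx\le\min\Big\{\frac{6|y|\,\omega(|y|)}{r},\ 2|I|\Big\}.
\end{equation}
For the first bound, the increment is at most $3\omega(|y|)/r$, and its $L^1$ norm is at most
$2|y|$ because $G$ has total variation $2$. For the second, $0\le G\le 1$ and $G$ vanishes
outside $I$.

\subsection{Choices for parameters}\label{sec:param}
In the proof of Theorem~\ref{thm:main} we take
\[
a=0.55,\qquad \alpha=0.01,\qquad \beta=0.26,\qquad p=3.9,\qquad \epsilon=0.01 .
\]
The constraints they have to satisfy are
\[
4a+1<\tfrac{13}{4},\qquad p<4,\qquad p\beta>1+\epsilon,\qquad 2(\alpha+\beta)<a .
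\]

\part{Welding solution for the two copies}\label{part:weld}

\section{Conformal welding and the energy condition}

We use three known facts.
\begin{itemize}
\item[(W1)] Two real-analytic diffeomorphisms of $\T$ have a normalized welding, and its maps
$f_\pm$ extend conformally across the unit circle. This is the uniformization theorem, applied
to the two disks glued along a thin annulus.
\item[(W2)] The harmonic extension of a smooth function $G$ to either side of the unit circle
has Dirichlet integral at most $\mathcal E(G)$. This follows from Douglas' formula
\cite[Chapter 2]{Ahl}.
\item[(W3)] If a Jordan domain has a H\"older continuous Riemann map, then every homeomorphism
of $\hat\C$ that is conformal off its boundary is a M\"obius map \cite{JS}.
\end{itemize}

Call a pair of homeomorphisms $(h_+,h_-)$ \emph{admissible} if there are $K,C,\delta>0$ with
\begin{equation}\label{eq:adm}
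b_N^K(h_+,t)+b_N^K(h_-,t)\le(1-\delta)N+C\qquad\text{for all }t\in\T,\ N>0 .
\end{equation}

\begin{theorem}\label{thm:crit}
Let $0<a\le 1$. An admissible pair with $\|h_\pm\|_a<\infty$ has a H\"older welding, unique up
to M\"obius maps. On any set of admissible pairs on which $\|h_\pm\|_a$ is bounded, the
normalized loop $\eta$ depends continuously on $(h_+,h_-)$ for uniform convergence.
\end{theorem}

\begin{proof}
Let $(h_+^k,h_-^k)$ be \emph{any} sequence of pairs of real-analytic diffeomorphisms that
converges uniformly to $(h_+,h_-)$ and has $\sup_k\|h_\pm^k\|_a<\infty$. Convolving the lifts
of $h_\pm$ with the Poisson kernel gives such a sequence, and does not increase $\|\cdot\|_a$.
Let $\eta_k,f_\pm^k$ be the normalized weldings from (W1). By Koebe's theorem, $|\eta_k|\le2$.
Choose $r_0<\frac12$ so that all the arcs $(h_-^k)^{-1}(B(t,r_0))$ have length at most
$\frac18$. Call a scale $r\le r_0$ \emph{good} at $t$ if it is $K$-good at $t$ for both $h_+$
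and $h_-$.

\step{Separation at a good scale}
Let $r$ be good at $t$. Put $E=\eta_k(\overline{B(t,r/2)})$ and $F=\eta_k(\T\setminus B(t,r))$.
We claim that, for all large $k$,
\begin{equation}\label{eq:sep}
\dist(E,F)\ge\kappa\diam E,\qquad\text{where }\kappa=\tfrac1{16}e^{-4\pi(K+1)} .
\end{equation}
By \eqref{eq:incr} with $I=\T$ and dominated convergence,
$\mathcal E(g_{t,r}\circ h^k_\pm)\le K+1$ for large $k$. Extend these two functions
harmonically to their disks, and transport them by $f^k_\pm$. The results agree on the curve,
where both equal $g_{t,r}\circ\eta_k^{-1}$. By (W2) they form a locally Lipschitz function $u$
on $\C$ with
\[
u=1\text{ on }E,\qquad u=0\text{ on }F,\qquad \int_\C|\nabla u|^2\le2(K+1).
\]
The normalization gives, for $w\in F$,
\[
1=\Big|\int_\T\big(f^k_-(e^{2\pi ix})-w\big)e^{-2\pi ix}\,dx\Big|\le\diam F+\tfrac48 .
\]
Hence $\diam F\ge\frac12\ge\frac18\diam E$. Take a point of $E$ nearest to $F$. Every circle
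around it with radius $\rho$ between $\dist(E,F)$ and $\frac1{16}\diam E$ meets both $E$ and
$F$. On such a circle $\int|\nabla u|^2\,|dz|\ge1/(2\pi\rho)$, by Cauchy--Schwarz. Integrating
in $\rho$ gives \eqref{eq:sep}.

\step{Equicontinuity}
Fix $t$ and $N$. By \eqref{eq:adm}, the good scales in $[e^{-N},r_0]$ have logarithmic measure
at least $\delta N-C'$, with $C'$ independent of $t$ and $N$. So we can choose good scales
$r_1>\dots>r_L\ge e^{-N}$ with $r_{i+1}\le r_i/2$ and $L\ge(\delta N-C')/2$. Let $k$ be so
large that \eqref{eq:sep} holds at each of them, and put
\[
w_i=\eta_k(t+r_i),\qquad d_i=\diam\eta_k\big(\overline{B(t,r_i)}\big).
\]
For $i<j$, \eqref{eq:sep} at scale $r_i$ gives $|w_i-w_j|\ge\kappa d_j$. Thus the points
$w_i,\dots,w_{i+m}$ are $\kappa d_{i+m}$-separated and lie in a set of diameter $d_i$.
Comparing areas of disks gives $m(\kappa d_{i+m}/2)^2\le(2d_i)^2$. For
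$m=\lceil64/\kappa^2\rceil$ this says $d_{i+m}\le d_i/2$. Since $d_1\le4$, we obtain
\begin{equation}\label{eq:hold}
\limsup_{k\to\infty}\ \diam\eta_k\big(B(t,e^{-N})\big)\le C''e^{-cN},
\end{equation}
with $C'',c>0$ independent of $t$ and $N$. In particular the sequence $(\eta_k)$ is
equicontinuous.

\step{Existence}
Pass to a subsequence with $\eta_k\to\eta$ uniformly. By \eqref{eq:hold}, $\eta$ is H\"older.
By the maximum principle, $f_+^k$ and $f_-^k(z)-z$ converge uniformly on their closed disks.
The limits give holomorphic maps $f_\pm$ with boundary values $\eta\circ h_\pm$, and
$f_-(z)=z+O(1/z)$. These boundary values are H\"older, so $f_\pm$ are H\"older up to the
boundary (Hardy--Littlewood).

As $f_-$ is not constant, the reflection principle shows that $\eta$ is not constant on any
arc. Given $s\ne t$, choose a scale $r<\dist(s,t)$ that is good at $t$. Letting $k\to\infty$
in \eqref{eq:sep} gives
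\[
|\eta(s)-\eta(t)|\ge\kappa\diam\eta(B(t,r/2))>0 .
\]
So $\eta$ is injective. By the argument principle, $f_\pm$ are conformal onto the two sides of
$\Gamma=\eta(\T)$.

\step{Uniqueness}
If $\tilde f_\pm$ is another welding, the maps $\tilde f_\pm\circ f_\pm^{-1}$ agree on
$\Gamma$. They define a homeomorphism of $\hat\C$ that is conformal off $\Gamma$, and it is
M\"obius by (W3). Thus the normalized welding is unique, and the whole sequence $\eta_k$
converges to $\eta$.

\step{Continuity}
Let admissible pairs with bounded norms $\|\cdot\|_a$ converge uniformly to $(h_+,h_-)$. By
what we have just proved, the $k$th pair has a Poisson smoothing that is within $1/k$ of it,
and whose normalized loop is within $1/k$ of its own. These smoothings form a sequence of the
kind fixed at the start of the proof. So their loops converge to $\eta$, and hence so do the
loops of the given pairs.
\end{proof}

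\section{Proof of Theorem \ref{thm:main}}

The following estimate for a single field is proved in Part~\ref{part:dev}.

\begin{theorem}[Fewer than half of the scales are bad]\label{thm:dev}
There is a constant $K$ with the following property. Almost surely, for every
$\gamma\in[0,1/3]$ there is $C<\infty$ such that
\[
b_N^K(h_\gamma,t)\le\tfrac{27}{55}N+C\qquad\text{for all }t\in\T,\ N>0 .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:moments} gives (1). It also shows that $h_\pm$ depend continuously on
$\gamma_\pm$, with $\|h_\pm\|_a$ bounded. Apply Theorem~\ref{thm:dev} to each field. Since
$b_N^K(h_++\theta,t)=b_N^K(h_+,t-\theta)$, every pair $(h_++\theta,h_-)$ is admissible with
$\delta=1/55$. Theorem~\ref{thm:crit} gives (2) and (3).
\end{proof}

\part{Deviation estimates for the bad scales}\label{part:dev}

\section{Counting the bad scales}

This section is deterministic. It bounds the bad scales by a sum of local mass ratios.

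Fix $0<\alpha\le1$, an integer $D\ge1$ and $M\ge1$. Let $s_j=e^{-j}$ and $I_j=[-s_j,s_j]$. For
a measure $\nu$ of full support on $[-1,1]$ and $j\ge0$, put
\[
u_j=s_j^\alpha\big\|\nu|_{I_j\setminus I_{j+D}}\big\|_\alpha,\qquad
\ell_j=\tfrac12\min_\pm\nu\big(\pm[s_{j+1},s_j]\big),\qquad
R_j(\nu)=\frac{u_j}{\ell_{j+D}} .
\]
The ratio $R_j$ depends only on the restriction of $\nu$ to $\{s_{j+D+1}\le|y|\le s_j\}$. It is
unchanged when $\nu$ is multiplied by a constant.

Around $x\in\T$ we use the chart $\psi_x(y)=x+\frac1\pi\arctan y$, which satisfies
$\frac1{2\pi}\le\psi_x'\le\frac1\pi$ on $[-1,1]$. For a measure $\mu$ on $\T$, write
$\psi_x^*\mu(J)=\mu(\psi_x(J))$ and
\[
S_n(\mu,x)=\frac1D\sum_{j=0}^{n-1}\log\Big(1+\frac{R_j(\psi_x^*\mu)}{M}\Big).
\]

\begin{lemma}\label{lem:count}
Let $\alpha\le a\le1$, and let $h$ be a homeomorphism of $\T$ with $\|h\|_a<\infty$. Put
$\mu=dh$ and $K=24\pi M/\alpha+4$. There is $C<\infty$ such that, for all $n\ge1$ and all
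$x,t\in\T$ with $\dist(t,h(x))\le e^{-an}$,
\[
b^K_{an}(h,t)\le\alpha n+S_n(\mu,x)+C .
\]
\end{lemma}

\begin{proof}
Let $\nu=\psi_x^*\mu$ and $U_j=s_j^\alpha\|\nu|_{I_j}\|_\alpha$. Since $\|\cdot\|_\alpha$ is
subadditive,
\begin{equation}\label{eq:rec}
U_j\le u_j+e^{\alpha D}U_{j+D}.
\end{equation}

\step{A supply of good scales}
We claim that a scale $r\ge e^{-an}$ is $K$-good at $t$ whenever
\begin{equation}\label{eq:good}
U_j/M\le r\le\ell_j\qquad\text{for some }j .
\end{equation}
Let $I=\psi_x(I_j)$, so that $|I|\le s_j$. This arc has mass at least $2\ell_j\ge 2r$ on each
side of $x$. Hence $h(I)\supset B(h(x),2r)\supset B(t,r)$, and \eqref{eq:incr} applies. For
$\rho\le\frac12$ we have $\omega(\rho)\le U_j(2\pi\rho/s_j)^\alpha\le2\pi Mr(\rho/s_j)^\alpha$.
Therefore
\[
\mathcal E(g_{t,r}\circ h)\le2\int_0^{s_j}12\pi M\Big(\frac y{s_j}\Big)^\alpha\frac{dy}y
+2\int_{s_j}^\infty\frac{2s_j}{y^2}\,dy=K .
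\]

\step{Covering the bad scales}
We have $U_j\le2\|\mu\|_ae^{-aj}$ for every $j$. For $j<D$ we have $U_j\ge\frac12\nu(I_D)$,
which is bounded below uniformly in $x$. So, outside a set of logarithmic measure at most $C$,
every $r\in[e^{-an},\frac12)$ satisfies
\begin{equation}\label{eq:range}
Mr<U_j\ \text{ for all }j<D,\qquad U_j\le Mr\ \text{ for all }j\ge n .
\end{equation}
Fix a residue class modulo $D$. Let $r$ be a bad scale satisfying \eqref{eq:range}, and let $j$
be the last index in the class with $Mr<U_j$. Then $j<n$ and $U_{j+D}\le Mr$. Since $r$ is
bad, \eqref{eq:good} forces $r>\ell_{j+D}$. With $c_j=\max\{\ell_{j+D},U_{j+D}/M\}$,
inequality \eqref{eq:rec} now gives
\[
c_j\le r<\frac{U_j}M\le\Big(\frac{R_j}M+e^{\alpha D}\Big)c_j .
\]
This range of $r$ has logarithmic measure at most $\alpha D+\log(1+R_j/M)$. Sum over the
indices $j<n$ in the class, and then average over the $D$ classes.
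\end{proof}

\section{Decoupling}

The ratios $R_j$ see the field only modulo constants, and only on an annulus. This makes them
identically distributed, up to a bounded factor, and independent enough for the next bound.

\begin{proposition}\label{prop:exp}
Let $\Lambda$ be the interval $[0,1/3]$ or a single point of $[0,\sqrt2)$. Suppose that
$\sup_{\gamma\in\Lambda}\|\tau_\gamma\|_\alpha\in L^m$, where $m>1$. For any $0<p<m$ and
$\epsilon>0$ there are $D$ and $M$ such that
\[
\E\sup_{\gamma\in\Lambda}e^{pS_n(\tau_\gamma,x)}\le e^{\epsilon n}
\qquad\text{for all }n\ge1,\ x\in\T .
\]
\end{proposition}

\begin{proof}
By rotation invariance we may take $x=0$. Write $\psi=\psi_0$.

\step{Scaling}
Since $e^{2\pi i\psi(y)}=\frac{1+iy}{1-iy}$, the field $Y=X\circ\psi$ on $\R$ has covariance
\[
-\log|y-y'|+k(y)+k(y'),\qquad k(y)=\tfrac12\log\tfrac{1+y^2}2 .
\]
For test functions $\sigma$ of integral zero, the terms involving $k$ cancel:
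\begin{equation}\label{eq:var}
\E\,Y(\sigma)^2=\iint\log\frac1{|y-y'|}\,\sigma(y)\sigma(y')\,dy\,dy'=:\|\sigma\|^2 .
\end{equation}
So the law of $Y$ modulo constants is invariant under dilations. Let $Y_\eps$ be a
mollification in the variable $y$. Its variance is $\log\frac1\eps+2k(y)+\mathrm{const}+o(1)$,
so (G1) of Appendix~\ref{app:mom} gives
\[
\nu_\gamma:=\lim_{\eps\to0}\eps^{\gamma^2/2}e^{\gamma Y_\eps(y)}\,dy
=c_\gamma(1+y^2)^{1+\gamma^2/2}\,\psi^*\tau_\gamma ,
\]
with $c_\gamma>0$ deterministic. We use the right side as the version of $\nu_\gamma$. On
$[-1,1]$ the density varies by a factor of at most $4$. Hence $R_j(\nu_\gamma)$ and
$R_j(\psi^*\tau_\gamma)$ agree up to a factor $4$.

Let $Z_j=\sup_{\gamma\in\Lambda}R_j(\nu_\gamma)$. The ratio is lower semicontinuous in
$\gamma$, so the supremum can be taken over a countable dense set. Let $H_j$ be the closed span
of the variables $Y(\sigma)$, where $\sigma$ is smooth, has integral zero, and is supported in
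\[
A_j=\{s_{j+D+2}<|y|<s_{j-1}\}.
\]
Subtracting from $Y_\eps$ a smooth average of $Y$ over $A_j$ multiplies $\nu_\gamma$ by a
constant, and so does not change $R_j$. It follows that $Z_j$ is measurable with respect to
$H_j$ and, by dilation invariance, that all the $Z_j$ have the same law.

The numerator of $R_0(\psi^*\tau_\gamma)$ is at most $\|\tau_\gamma\|_\alpha$. The reciprocal
of its denominator has all moments, with the supremum over $\Lambda$ inside the expectation, by
(G2) or Lemma~\ref{lem:moments}. By H\"older's inequality,
\begin{equation}\label{eq:Z}
\E Z_0^{m'}<\infty\qquad\text{for all }0<m'<m\text{ and all }D .
\end{equation}

\step{Bounded overlap}
We show that, for an absolute constant $C_0$ and $q=D+C_0$,
\begin{equation}\label{eq:overlap}
\E\Big(\sum_{j<n}\xi_j\Big)^2\le q\sum_{j<n}\E\,\xi_j^2\qquad\text{whenever }\xi_j\in H_j .
\end{equation}
By density we may assume $\xi_j=Y(\sigma_j)$, with $\sigma_j$ as above. Let
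$\sigma=\sum_j\sigma_j$, and let $v(z)=-\int\log|z-y|\,\sigma(y)\,dy$ be its potential in $\C$.
Write $\mathcal D(w)=\frac1{2\pi}\int_\C|\nabla w|^2$. Green's formula and Cauchy--Schwarz give
\[
\|\sigma\|^2=\int_\R v\sigma=\mathcal D(v),\qquad
\Big|\int_\R w\sigma_j\Big|\le\mathcal D(w)^{1/2}\|\sigma_j\|
\]
for every bounded Lipschitz function $w$.

Regard $A_j$ as an annulus in $\C$, and define $w_j$ as follows. On $A_j$ let $w_j=v$. On each
of the two adjoining annuli $T$ with ratio of radii $e$, let $w_j=v_T+\chi\,(v-v_T)$. Here
$v_T$ is the mean of $v$ on $T$, and $\chi$ is affine in $\log|z|$, equal to $1$ on the circle
shared with $A_j$ and to $0$ on the other. Beyond $T$, let $w_j=v_T$. The Poincar\'e inequality
on $T$ gives $\int_T|\nabla w_j|^2\le C\int_T|\nabla v|^2$, and $C$ is absolute by scaling.

Almost every point lies in at most $D+3$ of the annuli $A_j$ and in at most two of the annuli
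$T$. So $\sum_j\mathcal D(w_j)\le q\,\mathcal D(v)$ with $C_0=3+2C$. Since $w_j=v$ on the
support of $\sigma_j$,
\[
\|\sigma\|^2=\sum_j\int_\R w_j\sigma_j
\le\sqrt q\,\|\sigma\|\Big(\sum_j\|\sigma_j\|^2\Big)^{1/2}.
\]
By \eqref{eq:var}, this is \eqref{eq:overlap}.

\step{Conclusion}
Choose $D$ so large that $m':=pq/D<m$. By \eqref{eq:overlap} and Lemma~\ref{lem:BL},
\[
\E\sup_{\gamma\in\Lambda}e^{pS_n(\tau_\gamma,0)}
\le\E\prod_{j<n}\Big(1+\frac{4Z_j}M\Big)^{p/D}
\le\Big[\E\Big(1+\frac{4Z_0}M\Big)^{m'}\Big]^{n/q}.
\]
By \eqref{eq:Z} and dominated convergence, the bracket tends to $1$ as $M\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:dev}}

Use the parameters of Section~\ref{sec:param}. By Lemma~\ref{lem:moments} and
$\|\cdot\|_\alpha\le\|\cdot\|_a$ on $\T$, Proposition~\ref{prop:exp} applies with
$\Lambda=[0,1/3]$ and $m=4$. Fix the resulting $D$ and $M$. Let $\mathcal N_n$ consist of
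$\lceil ne^n\rceil$ equally spaced points of $\T$. Markov's inequality gives
\[
\Prob\Big(\max_{x\in\mathcal N_n}\sup_{\gamma\le1/3}S_n(\tau_\gamma,x)>\beta n\Big)
\le\lceil ne^n\rceil e^{(\epsilon-p\beta)n},
\]
which is summable. So almost surely, for all large $n$, we have $S_n(\tau_\gamma,x)\le\beta n$
for all $x\in\mathcal N_n$ and all $\gamma\le1/3$.

Every $t$ is within $\|h_\gamma\|_a(ne^n)^{-a}$ of $h_\gamma(\mathcal N_n)$, and this is at
most $e^{-an}$ for large $n$. Since $S_n(dh_\gamma,x)=S_n(\tau_\gamma,x)$,
Lemma~\ref{lem:count} gives
\[
b^K_{an}(h_\gamma,t)\le(\alpha+\beta)n+C
\]
for all $t$ and all large $n$. Take $n=\lceil N/a\rceil$, and enlarge $C$ to cover the
remaining small values of $N$. As $(\alpha+\beta)/a=27/55$, this proves Theorem~\ref{thm:dev},
and with it Theorem~\ref{thm:main}. \qed

\part{Subcritical range, Open problems and Appendices}\label{part:last}

\section{The whole subcritical range}

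For fixed parameters, we can replace the grid $\mathcal N_n$ by a point sampled from the chaos.

\begin{proof}[Proof of Theorem~\ref{thm:sub}]
Let $\tau_\pm$ be the two chaos measures, and let $1<p_\pm<m_\pm<2/\gamma_\pm^2$. The exponent
in (G2) satisfies $\zeta(m)-1=(m-1)(1-\gamma^2m/2)$, which is positive at
$(\gamma_\pm,m_\pm)$. Summing (G2) over dyadic arcs, as in Lemma~\ref{lem:moments}, gives
$a\in(0,1)$ with $\|\tau_\pm\|_a\in L^{m_\pm}$. Fix a small $\epsilon>0$ and put
$\alpha=\epsilon a$.

\step{One field}
We drop the sign. Proposition~\ref{prop:exp} provides $D$ and $M$ with
$\E e^{pS_n(\tau,x)}\le e^{\epsilon an}$. Multiplying $\tau$ by the weight in (G3) changes each
$R_j(\psi_x^*\tau)$ by a factor of at most $C_D$, independent of $j$. After replacing $M$ by
$C_DM$, we therefore get from (G3)
\[
\E\int_\T e^{pS_n(\tau,x)}\,\tau(dx)\le e^{\epsilon an}.
\]
Put $\Sigma_n(t)=S_n(\tau,h^{-1}(t))$. By Markov's inequality and Borel--Cantelli, almost
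surely there is $C$ with
\begin{equation}\label{eq:root}
\int_\T e^{p\Sigma_n(t)}\,dt\le Ce^{2\epsilon an}\qquad\text{for all }n .
\end{equation}
Lemma~\ref{lem:count} says that
\begin{equation}\label{eq:near}
b^K_{an}(h,t)\le\epsilon an+\Sigma_n(t')+C\qquad\text{whenever }\dist(t,t')\le e^{-an}.
\end{equation}
Fix a realization on which these bounds hold for both fields, and use the larger of the two
constants $K$. By Theorem~\ref{thm:crit}, it remains to check \eqref{eq:adm}. It is enough to
do so for $N=an$.

\step{Every rotation}
If $\gamma_+^2+\gamma_-^2<2$, choose $p_\pm$ with $1/p_++1/p_-<1$. By \eqref{eq:root}, every
arc of length $e^{-an}$ contains a point $t'$ with
$\Sigma^\pm_n(t')\le(1+2\epsilon)an/p_\pm+C$. By \eqref{eq:near},
\[
b^K_{an}(h_\pm,t)\le\Big(\epsilon+\frac{1+2\epsilon}{p_\pm}\Big)an+C\qquad\text{for all }t .
\]
For small $\epsilon$ the two coefficients add up to less than $1$, which gives \eqref{eq:adm}
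for every $\theta$.

\step{Almost every rotation}
In general, choose $p_+=p_-=p>1$. By Fubini's theorem and \eqref{eq:root},
\[
\int_\T\int_\T e^{p(\Sigma_n^+(t-\theta)+\Sigma_n^-(t))}\,dt\,d\theta\le Ce^{4\epsilon an}.
\]
By Borel--Cantelli in $\theta$, for almost every $\theta$ the inner integral is at most
$C_\theta e^{5\epsilon an}$ for all $n$. Then every arc of length $e^{-an}$ contains a point
$t'$ with $\Sigma_n^+(t'-\theta)+\Sigma_n^-(t')\le(1+5\epsilon)an/p+C_\theta$. By
\eqref{eq:near},
\[
b^K_{an}(h_++\theta,t)+b^K_{an}(h_-,t)\le\Big(2\epsilon+\frac{1+5\epsilon}p\Big)an+C_\theta
\qquad\text{for all }t .
\]
For small $\epsilon$ the coefficient is less than $1$.
\end{proof}

\section{Further research directions}

\begin{enumerate}
\item \textbf{A prescribed rotation.} When $\gamma_+^2+\gamma_-^2\ge2$,
Theorem~\ref{thm:sub} says nothing about the particular value $\theta=0$. For independent
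fields we expect that value not to be exceptional.
\item \textbf{Continuity.} We prove continuity in the parameters only on $[0,1/3]^2$. A version
of \eqref{eq:root} that is uniform in $\gamma$ would extend it.
\item \textbf{Critical case.} At $\gamma=\sqrt2$ there is no moment of order $m>1$ and $h$ is
not H\"older, so both the criterion and the estimate would have to change.
\end{enumerate}

\appendix

\section{Moment estimates}\label{app:mom}

The following facts hold for each fixed $\gamma\in[0,\sqrt2)$. See \cite{Ber,Sha} for (G1), and
\cite{RV,RhV,BP} for (G2) and (G3). The last one is used only for Theorem~\ref{thm:sub}.
\begin{itemize}
\item[(G1)] The limit defining $\tau_\gamma$ exists in probability, and in $L^1$ on each arc.
It does not depend on the regularization. In particular, one may mollify in any smooth
coordinate.
\item[(G2)] For $m<0$ and for $1<m<2/\gamma^2$, every arc $J$ satisfies
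$\E\,\tau_\gamma(J)^m\le C|J|^{\zeta(m)}$, where $\zeta(m)=m-\frac{\gamma^2}2m(m-1)$.
\item[(G3)] (Girsanov.) For measurable $\Phi\ge0$,
\[
\E\int_\T\Phi(\tau_\gamma,x)\,\tau_\gamma(dx)
=\int_\T\E\,\Phi\big(|e^{2\pi i\,\cdot}-e^{2\pi ix}|^{-\gamma^2}\tau_\gamma,\ x\big)\,dx .
\]
\end{itemize}
The next lemma moves the supremum over $\gamma$ inside the expectation.

\begin{lemma}\label{lem:moments}
Let $a=0.55$. There is a version of $(\tau_\gamma)_{0\le\gamma\le1/3}$ for which
$\gamma\mapsto\tau_\gamma[0,\cdot\,]$ is continuous in the uniform norm and, for all $m>0$ and
all arcs $J$,
\[
\E\sup_\gamma\|\tau_\gamma\|_a^4<\infty,\qquad
\E\sup_\gamma\tau_\gamma(J)^{-m}\le C|J|^{-b},
\]
where $C$ and $b$ depend only on $m$. Almost surely, the maps $h_\gamma$ and $h_\gamma^{-1}$
are H\"older continuous, uniformly in $\gamma$.
\end{lemma}

\begin{proof}
For a dyadic arc $J$ and $z\in\C$, let
$\tau_{z,\eps}(J)=\int_Je^{zX_\eps-z^2\E X_\eps^2/2}\,dx$. The covariances
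$\E X_\eps(x)X_{\eps'}(x')$ converge off the diagonal, and are at most $C-\log\dist(x,x')$ in
absolute value. So for $|z|^2\le\frac18$ the variables $\tau_{z,\eps}(J)$ are Cauchy in $L^2$,
by dominated convergence, and
\[
\E|\tau_{z,\eps}(J)|^4\le C\int_{J^4}\prod_{i<j}\dist(x_i,x_j)^{-1/8}\,dx_1\cdots dx_4
\le C|J|^{13/4}.
\]
For the last bound, integrate one variable at a time and use H\"older's inequality. Now apply
Cauchy's formula on the circle $|z|=8^{-1/2}>\frac13$. Along a subsequence, almost surely,
$\tau_{z,\eps}(J)$ converges locally uniformly inside this circle to a holomorphic function
$\tau_z(J)$, for every dyadic $J$. Moreover
\begin{equation}\label{eq:cauchy}
\E\sup_{|z|\le1/3}\big(|\tau_z(J)|^4+|\partial_z\tau_z(J)|^4\big)\le C|J|^{13/4}.
\end{equation}
Since $4a+1<\frac{13}4$, the sum of $|J|^{-4a}\,\E\sup_\gamma\tau_\gamma(J)^4$ over all dyadic
arcs is finite. For real $\gamma$ the dyadic masses are nonnegative and additive, so they
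define non-atomic measures $\tau_\gamma$. Any arc is covered by two dyadic arcs of at most
twice its length, which gives the bound on $\|\tau_\gamma\|_a$. The functions
$\tau_\gamma[0,\cdot\,]$ are thus equicontinuous, and they are continuous in $\gamma$ at dyadic
points. This gives continuity in the uniform norm.

For the negative moments it suffices to treat dyadic $J$. Let $X'$ be an independent copy of
$X$. Then $\tau_\gamma(J)$ is the conditional expectation, given $X$, of the chaos mass with
parameter $\frac13$ of the field $3\gamma X+\sqrt{1-9\gamma^2}\,X'$, which has the law of $X$.
By Jensen's inequality, $\E\tau_\gamma(J)^{-m}\le\E\tau_{1/3}(J)^{-m}$ for every $m>0$. For
$\delta>0$, differentiation in $\gamma$ gives
\[
\sup_\gamma\,(\tau_\gamma(J)+\delta)^{-m}
\le|J|^{-m}+m\int_0^{1/3}|\partial_\gamma\tau_\gamma(J)|\,\tau_\gamma(J)^{-m-1}\,d\gamma .
\]
Take expectations, use Cauchy--Schwarz, \eqref{eq:cauchy} and (G2), and let $\delta\to0$. This
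proves the second bound. Summing it over dyadic arcs, with $m=1$, shows that almost surely
$\inf_\gamma\tau_\gamma(J)\ge c|J|^{b+2}$ for all arcs $J$, with a random $c>0$. The H\"older
bounds for $h_\gamma$ and $h_\gamma^{-1}$ follow.
\end{proof}

\section{Gaussian fields}

The next lemma is \cite[Theorem 1(i)]{CDP} with equal exponents. For completeness we include
the stochastic calculus argument, which goes back to Neveu \cite{Nev}.

\begin{lemma}[Gaussian Brascamp--Lieb inequality]\label{lem:BL}
Let $H_1,\dots,H_n$ be closed subspaces of a separable Gaussian Hilbert space, and let $q\ge1$.
Suppose that $\E(\sum_j\xi_j)^2\le q\sum_j\E\xi_j^2$ whenever $\xi_j\in H_j$. If $F_j\ge0$ is
measurable with respect to $H_j$ for each $j$, then
\[
\E\prod_jF_j\le\prod_j\big(\E F_j^q\big)^{1/q}.
\]
\end{lemma}

\begin{proof}
By truncation and martingale convergence, we may assume that the $H_j$ are finite-dimensional
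and that each $F_j$ lies between two positive constants. Write $F_j=\varphi_j(P_jW_1)$, where
$W$ is a standard Brownian motion in $\sum_jH_j$ and $P_j$ is the orthogonal projection onto
$H_j$. The martingale $M_j(t)=\E[F_j^q\mid W_s,\ s\le t]$ is a function of $t$ and $P_jW_t$.
Hence $dM_j=M_j\langle v_j,dW\rangle$ with $v_j\in H_j$. By It\^o's formula, the bounded
process $\Pi=\prod_jM_j^{1/q}$ has drift
\[
\frac{\Pi}{2q^2}\Big(\Big|\sum_jv_j\Big|^2-q\sum_j|v_j|^2\Big)\le0 .
\]
So $\E\,\Pi(1)\le\Pi(0)$, which is the claim.
\end{proof}

\begin{thebibliography}{AJKS}

\bibitem[Ahl]{Ahl} L.~V. Ahlfors, \emph{Conformal Invariants}, McGraw-Hill, 1973.

\bibitem[AHS]{AHS} M. Ang, N. Holden and X. Sun, \emph{The SLE loop via conformal welding of
quantum disks}, Electron. J. Probab. 28 (2023).

\bibitem[AJKS]{AJKS} K. Astala, P. Jones, A. Kupiainen and E. Saksman, \emph{Random conformal
weldings}, Acta Math. 207 (2011), 203--254.

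\bibitem[Ber]{Ber} N. Berestycki, \emph{An elementary approach to Gaussian multiplicative
chaos}, Electron. Commun. Probab. 22 (2017).

\bibitem[BP]{BP} N. Berestycki and E. Powell, \emph{Gaussian free field and Liouville quantum
gravity}, arXiv:2404.16642.

\bibitem[BK]{BK} I. Binder and T. Kojar, \emph{Inverse of the Gaussian multiplicative chaos:
Lehto welding of independent quantum disks}, arXiv:2311.18163.

\bibitem[CDP]{CDP} W.-K. Chen, N. Dafnis and G. Paouris, \emph{Improved H\"older and reverse
H\"older inequalities for Gaussian random vectors}, Adv. Math. 280 (2015), 643--689.

\bibitem[FS]{FS} S. Fan and J. Sung, \emph{Quasi-invariance for SLE welding measures},
arXiv:2502.15669.

\bibitem[Hua]{Hua} L. Huang, \emph{Collet--Eckmann type conditions and conformal welding of
unicritical quadratic laminations}, arXiv:2505.02965.

\bibitem[JS]{JS} P.~W. Jones and S.~K. Smirnov, \emph{Removability theorems for Sobolev
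functions and quasiconformal maps}, Ark. Mat. 38 (2000), 263--279.

\bibitem[KMS]{KMS} A. Kupiainen, M. McAuley and E. Saksman, \emph{Conformal welding of
independent Gaussian multiplicative chaos measures}, arXiv:2305.18062.

\bibitem[LR]{LR} P. Lin and S. Rohde, \emph{Conformal welding of dendrites}, preprint, 2018.

\bibitem[Nev]{Nev} J. Neveu, \emph{Sur l'esp\'erance conditionnelle par rapport \`a un
mouvement brownien}, Ann. Inst. H. Poincar\'e Sect. B 12 (1976), 105--109.

\bibitem[RhV]{RhV} R. Rhodes and V. Vargas, \emph{Gaussian multiplicative chaos and
applications: a review}, Probab. Surv. 11 (2014), 315--392.

\bibitem[RV]{RV} R. Robert and V. Vargas, \emph{Gaussian multiplicative chaos revisited},
Ann. Probab. 38 (2010), 605--631.

\bibitem[Sha]{Sha} A. Shamov, \emph{On Gaussian multiplicative chaos}, J. Funct. Anal. 270
(2016), 3224--3261.

\bibitem[She]{She} S. Sheffield, \emph{Conformal weldings of random surfaces: SLE and the
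quantum gravity zipper}, Ann. Probab. 44 (2016), 3474--3545.

\bibitem[VW]{VW} F. Viklund and Y. Wang, \emph{Interplay between Loewner and Dirichlet energies
via conformal welding and flow-lines}, Geom. Funct. Anal. 30 (2020), 289--321.

\end{thebibliography}

\end{document}
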